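\documentclass{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
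\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\udim}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\begin{document}
\title[Non-abelian Tutte polynomials]{Non-abelian Tutte polynomials and their positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a polynomial in two variables to a quiver with a stability function and a dimension vector. For abelian representations it is the semistable Tutte polynomial of Mozgovoy and Reineke. In general it has Kac polynomials, cuspidal polynomials and Kostka--Foulkes polynomials among its specializations. We prove that its coefficients are non-negative for every numerically connected dimension vector. The main step is a vanishing theorem for the homology of Borcherds algebras, obtained from the geometry of configurations of points on an elliptic curve.
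\end{abstract}

\maketitle

\section{Introduction}
Mozgovoy and Reineke \cite[\S7]{MR} counted indecomposable semistable representations of a quiver in the abelian case, that is, for the dimension vector $\one=(1,\dots,1)$. For the trivial stability this count is the specialization $T(Q;1,q)$ of the Tutte polynomial $T(Q;t,q)$ of the underlying graph. They proved that its coefficients are non-negative for any stability, and they conjectured two extensions. The first allows an arbitrary dimension vector and keeps $t=1$. The second restores the variable $t$ and keeps the dimension vector $\one$. In this paper we make both extensions at once.

Let $Q$ be a finite quiver, possibly with loops and oriented cycles, and let $Z$ be a stability function. Let $a_Z(Q,\al)(q)$ be the number of isomorphism classes of absolutely indecomposable $Z$-semistable representations of dimension vector $\al$ over $\bF_q$. For a ray $l$ in the upper half-plane, we define the \emph{non-abelian Tutte polynomials} $T_Z(Q,\al;t,q)$ by
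\begin{equation}\label{eq:def}
\Exp\bigg((t-1)\sum_{Z(\al)\in l}a_Z(Q,\al)x^\al\bigg)
=1+(t-1)\sum_{Z(\al)\in l}T_Z(Q,\al;t,q)x^\al,
\end{equation}
where $\Exp$ is the plethystic exponential in $t$, $q$ and $x$. If $Q$ is connected and $\al=\one$, this is the semistable Tutte polynomial of \cite{MR}.

The role of connected graphs is played by the following dimension vectors. Let $(-,-)$ be the symmetrized Euler form. We call $\al\ne0$ \emph{numerically connected} if $(\be,\ga)<0$ for every decomposition $\al=\be+\ga$ into non-zero dimension vectors. All vectors of Kac's fundamental region have this property, apart from the proper multiples of isotropic roots. Our main result is

\begin{theorem}\label{th:main}
For any quiver $Q$, any stability function $Z$ and any numerically connected dimension vector $\al$, we have $T_Z(Q,\al;t,q)\in\bN[t,q]$.
\end{theorem}

The statement fails for the vector $(2,2)$ of the Kronecker quiver, which is not numerically connected (Example \ref{ex:kron}).

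Several known positivity theorems concern specializations of this polynomial for the trivial stability.
\begin{itemize}
\item For $\al=\one$ it is the classical polynomial, whose positivity is due to Tutte~\cite{Tutte}.
\item For $t=1$ and indivisible $\al$ it is the Kac polynomial. Positivity of Kac polynomials was proved by Crawley-Boevey and Van den Bergh \cite{CBVdB} in the indivisible case, and by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV} in general.
\item For $t=0$ it is the absolutely cuspidal polynomial of Bozec and Schiffmann \cite{BS}, whose positivity was proved by Davison, Hennecart and Schlegel Mejia \cite{DHS}.
\item For framed quivers without loops and $q=0$ it is a Kostka--Foulkes polynomial of a Kac--Moody algebra \cite{Vis}. Positivity of these is due to Lusztig and Kato \cite{Lus,Kato} in finite type; see Slofstra \cite{Slo} for affine type.
\end{itemize}
Other relations between Tutte polynomials, Kac polynomials and Kostka--Foulkes polynomials appear in \cite{GLRV,AMRV,PS}. Both conjectures of \cite{MR} are obtained below (Corollaries \ref{cr:kac} and \ref{cr:tutte}).

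The two variables require different methods. For $q$ we apply the structure theorem for BPS algebras of \cite{DHS} to the cotangent stack of the stack of semistable representations. Together with a purity argument, it shows that the series $\sum a_Z(Q,\al)x^\al$ is the character of the positive part $\fn$ of a graded Borcherds algebra. This says nothing yet about $t$, since the left hand side of \eqref{eq:def} is then only the Euler characteristic of the Lie algebra homology $H_*(\fn,S\fn)$. Here $S\fn$ is the symmetric algebra of the adjoint representation. Our second result controls this homology.

\begin{theorem}\label{th:van}
Let $\fn$ be the positive part of the Borcherds algebra of an even symmetric Borcherds--Cartan matrix with index set $I$. Let $d\in\bN^I$ be numerically connected, and assume that $(d,i)\le0$ whenever $d_i\ge2$. Then
$$H_k(\fn,S\fn)_d=0\quad(k\ge2),\qquad
H_1(\fn,S^j\fn)_d\simeq H_0(\fn,S^{j+1}\fn)_d\quad(j\ge0).$$
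\end{theorem}

This is an analogue of the vanishing theorems of Hesselink and Broer \cite{Hes,Bro} for cotangent bundles of flag varieties. It gives a meaning to the coefficients of our polynomials.

\begin{theorem}\label{th:cat}
Let $\al$ be numerically connected, and assume that $(\al,v)\le0$ for every vertex $v$ with $\al_v\ge2$. Then the coefficient of $t^jq^k$ in $T_Z(Q,\al;t,q)$ is the dimension of the component of degree $(\al,k)$ in the space of coinvariants $(S^{j+1}\fn)_\fn$, where $\fn$ is the Lie algebra of Proposition \ref{pr:bps}.
\end{theorem}

To prove Theorem \ref{th:van}, we realize $H_*(\fn,S\fn)_d$ in the cohomology of a line bundle on the Fulton--MacPherson space of $\sum d_i$ points on an elliptic curve. The assumption on $d$ says that a certain combination of diagonals is nef, which makes Koll\'ar's vanishing theorem available. The description of Lie algebra homology by logarithmic forms goes back to Schechtman and Varchenko \cite{SV}. The observation that the Serre relations are an integrability condition on such forms is taken from the work of Ramadas, Looijenga and Belkale on conformal blocks \cite{Ram,Loo,Bel}.

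Section \ref{sec:prelim} fixes the notation and states the vanishing theorems that we use. Section \ref{sec:tutte} contains the elementary properties of the polynomials and some examples. The Lie algebra $\fn$ is constructed in Section \ref{sec:bps}. We relate its homology to configuration spaces in Section \ref{sec:conf} and prove Theorem \ref{th:van} in Section \ref{sec:van}. Theorems \ref{th:main} and \ref{th:cat} are deduced in Section \ref{sec:pos}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Quivers and stability}
We identify a vertex of $Q$ with the corresponding basis vector of $\bZ^{Q_0}$, and write
$$\chi(\al,\be)=\sum_{v\in Q_0}\al_v\be_v-\sum_{(a:v\to w)\in Q_1}\al_v\be_w,\qquad
(\al,\be)=\chi(\al,\be)+\chi(\be,\al).$$
A stability function is a homomorphism $Z:\bZ^{Q_0}\to\bC$ that sends every vertex to a non-zero number with argument in $(0,\pi]$. A representation $M$ is semistable if $\arg Z(\udim N)\le\arg Z(\udim M)$ for all non-zero $N\subset M$. The semistable representations with $Z(\udim M)$ on a ray $l$, together with zero, form an abelian subcategory closed under extensions.

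Let $R_Z(Q,\al)\subset R(Q,\al)$ be the semistable locus in the space of representations. For fixed $\al$, it is determined by the signs of the linear form $\be\mapsto\operatorname{Im}\big(Z(\be)\overline{Z(\al)}\big)$ on the finitely many vectors $0\le\be\le\al$. There is an integral linear form with the same signs. Hence $R_Z(Q,\al)$ has a good quotient $M_Z(Q,\al)$ by $\GL_\al$, which is projective over the affine quotient $M_0(Q,\al)$ of $R(Q,\al)$ \cite{King}.

Hua's formula \cite{Hua} expresses $a_Z(Q,\al)$ as a rational function of $q$. It takes integer values at all prime powers, so it is a polynomial. We put
$$A_l=\sum_{Z(\al)\in l}a_Z(Q,\al)x^\al .$$
We use $\Exp(f)=\exp\big(\sum_{r\ge1}\psi_r(f)/r\big)$, where $\psi_r$ raises every variable to its $r$-th power.

\subsection{Borcherds algebras}
An \emph{even symmetric Borcherds--Cartan matrix} is a symmetric integer matrix $(a_{ij})_{i,j\in I}$ with $a_{ii}\in\{2,0,-2,\dots\}$ and $a_{ij}\le0$ for $i\ne j$. It defines a form $(i,j)=a_{ij}$ on the free abelian group with basis $I$. The symmetrized Euler form of a quiver is an example. We write $\bN^I$ for the non-negative vectors with finite support and $|\ga|=\sum\ga_i$. An index $i$ is \emph{real} if $a_{ii}=2$ and \emph{imaginary} otherwise. For imaginary $i$ we have $(\ga,i)\le0$ for all $\ga\in\bN^I$.

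The positive part $\fn$ of the associated Borcherds algebra is the complex Lie algebra with generators $f_i$, $i\in I$, and relations
\begin{equation}\label{eq:serre}
(\ad f_i)^{1-a_{ij}}f_j=0\qquad\text{for $i\ne j$ such that $a_{ii}=2$ or $a_{ij}=0$.}
\end{equation}
It is graded by $\bN^I$, and $\ga$ is a \emph{root} if $\fn_\ga\ne0$. For real $i$, the reflection $s_i\ga=\ga-(\ga,i)i$ permutes the roots other than $i$ and preserves their multiplicities \cite{Bor}, \cite[\S11.13]{Kac}. Define
$$c(\ga)=\frac12\Big(\sum_i\ga_ia_{ii}-(\ga,\ga)\Big).$$
The next lemma is a form of a standard inequality for the Casimir operator.

\begin{lemma}\label{lm:casimir}
The Lie algebra $\fn$ is the quotient of the free Lie algebra on the $f_i$ by the ideal generated by all components of degree $\ga$ with $|\ga|\ge2$ and $c(\ga)\le0$.
\end{lemma}
\begin{proof}
The function $c$ vanishes on $I$ and on the degrees of the relations \eqref{eq:serre}. So it suffices to show that $c(\ga)>0$ for every root $\ga\notin I$. If $(\ga,i)>0$ for some $i$, then $i$ is real and $c(\ga)=c(s_i\ga)+(\ga,i)>0$ by induction on $|\ga|$. Otherwise all terms of $2c(\ga)=-\sum_i\ga_i(\ga-i,i)$ are non-negative, and a real index in the support of $\ga$ contributes a positive term. If $c(\ga)=0$, the support therefore consists of pairwise orthogonal imaginary indices. The corresponding generators commute, so $\fn_\ga=0$.
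\end{proof}

For $J\subset I$, let $\fn_J$ be the subalgebra generated by the $f_i$ with $i\in J$. For $j\notin J$ consider the $\fn_J$-module
$$V_J(j)=\bigoplus_{\ga\in\bN^J}\fn_{j+\ga}.$$
The part of a free Lie algebra that is linear in one generator is a free module of rank one over the free associative algebra on the other generators. Hence, if all indices in $J$ are real, $V_J(j)$ is generated by $f_j$ with defining relations $f_i^{1-a_{ij}}\cdot f_j=0$, $i\in J$. Regard $\fn_J$ as the negative part of a Kac--Moody algebra $\fg_J$ with simple coroots $h_i$. Then, by \cite[\S10.4]{Kac},
\begin{equation}\label{eq:module}
V_J(j)\simeq L(\la),\qquad \la(h_i)=-a_{ij},
\end{equation}
where $L(\la)$ is the irreducible module with highest weight $\la$.

\subsection{Numerically connected vectors}
We call a non-zero $d\in\bN^I$ numerically connected if $(\be,d-\be)<0$ for all $\be\in\bN^I$ with $\be\le d$ and $\be\ne0,d$. The support of such a vector is connected.

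\begin{lemma}\label{lm:fund}
Let $d$ have connected support, and assume that $(d,i)\le0$ whenever $d_i\ge2$. Then $d$ is numerically connected, unless it is divisible and $(d,d)=0$.
\end{lemma}
\begin{proof}
For $i$ in the support put $u_i=\be_i/d_i\in[0,1]$. We use Kac's identity
$$(\be,d-\be)=\sum_id_i(d,i)u_i(1-u_i)+\sum_{i<j}a_{ij}d_id_j(u_i-u_j)^2 .$$
No term is positive, as $u_i(1-u_i)=0$ for $d_i=1$. If all terms vanish and $\be\ne0,d$, then $u$ is a constant in $(0,1)$ and $(d,i)=0$ on the support.
\end{proof}

\subsection{Vanishing theorems}
We need two classical results.

\begin{theorem}[Koll\'ar {\cite[Ch.~10]{Kol}}]\label{th:kollar}
Let $f:Y\to W$ be a surjective morphism of smooth complex projective varieties. Let $D$ be a divisor on $Y$ numerically equivalent to $f^*M+B$, where $M$ is a nef and big $\bQ$-divisor, and $B$ has simple normal crossing support and rational coefficients in $[0,1)$. Then the sheaves $R^kf_*\omega_Y(D)$ are torsion-free and have no higher cohomology.
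\end{theorem}

For $f=\mathrm{id}$ this is the Kawamata--Viehweg theorem.

\begin{theorem}[Hesselink \cite{Hes}]\label{th:hess}
Let $\fn$ be the nilradical of a Borel subalgebra of a semisimple Lie algebra $\fg$, and let $V$ be a finite-dimensional $\fg$-module. Then the zero weight space of $H_k(\fn,S\fn\otimes V)$ vanishes for $k>0$.
\end{theorem}

Indeed, let $G$ be the simply connected group of $\fg$ and $\mathcal B$ its flag variety. The dual of this weight space is $\big(H^k(T^*\mathcal B,\cO)\otimes V^*\big)^G$, and the result of \cite{Hes} is that $H^k(T^*\mathcal B,\cO)=0$ for $k>0$.

\section{Non-abelian Tutte polynomials}\label{sec:tutte}
The left hand side of \eqref{eq:def} equals $1$ at $t=1$, so $T_Z(Q,\al;t,q)$ is a well-defined polynomial. Let us explain what it counts.

For an indecomposable representation $X$ over $\bF_q$, let $e_X$ be the degree over $\bF_q$ of the residue field of $\End X$. Semistability is invariant under field extensions. By Galois descent, $a_Z(Q,\al)(q^r)$ is the sum of the numbers $e_X$ over the semistable indecomposable $X$ with $e_X\mid r$ and $\udim X=e_X\al$. Taking logarithms, we obtain for every prime power $q$
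\begin{align}
\Exp\big((t-1)A_l\big)&=\prod_X\frac{1-x^{\udim X}}{1-t^{e_X}x^{\udim X}},\label{eq:prod1}\\
\Exp\Big(\frac{A_l}{1-q^{-1}}\Big)&=\prod_X\prod_{k\ge0}\frac1{1-q^{-ke_X}x^{\udim X}}.\label{eq:prod2}
\end{align}
The products run over the classes of semistable indecomposables on the ray $l$. Thus $(t-1)T_Z(Q,\al;t,q)$ counts all isomorphism classes of semistable representations of dimension vector $\al$. An isotypic summand $X^m$ contributes the factor $t^{me_X}-t^{(m-1)e_X}$ to the weight of a representation.

Recall from \cite[\S7]{MR} the set $\cG_Z(Q)$ of spanning subquivers that occur as supports of semistable abelian representations. For a graph $G$, let $k(G)$ be the number of its components and $n(G)=|G_1|-|G_0|+k(G)$. The semistable Tutte polynomial is
$$T_Z(Q;t,q)=\sum_{G\in\cG_Z(Q)}(t-1)^{k(G)-k(Q)}(q-1)^{n(G)}.$$

\begin{proposition}\label{pr:special}
\leavevmode
\begin{enumerate}
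\item If $Q$ is connected, then $T_Z(Q,\one;t,q)=T_Z(Q;t,q)$.
\item For any $\al$ we have $T_Z(Q,\al;1,q)=\sum_{r\mid\al}a_Z(Q,\al/r)(q^r)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Semistability of an abelian representation depends only on its support $G$. There are $(q-1)^{n(G)}$ isomorphism classes with this support. Each has $k(G)$ summands, which are pairwise non-isomorphic and absolutely indecomposable. So (1) follows from \eqref{eq:prod1}. For (2), differentiate $\exp\big(\sum_r(t^r-1)\psi_r(A_l)/r\big)$ at $t=1$.
\end{proof}

In the examples the stability is trivial.

\begin{example}
Let $Q$ be an extended Dynkin quiver with minimal imaginary root $\delta$. The roots with coefficient $1$ at the extending vertex give the character of the adjoint representation of the finite type algebra, plus a term $qx^\delta$. By Kostant's description of the generalized exponents of the adjoint representation,
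$$T(Q,\delta;t,q)=q+t^{m_1}+\dots+t^{m_r},$$
where the $m_i$ are the exponents. In type $A$ this is the Tutte polynomial of a cycle.
\end{example}

\begin{example}\label{ex:kron}
Let $Q$ have two vertices and $m$ parallel arrows, and let $\al=(2,2)$. For $m=3$ the vector $\al$ is numerically connected, and
$$T=t^3+(q+q^2)t^2+(1+q+2q^2+q^3+q^4)t+q+q^2+2q^3+q^4+q^5 .$$
For $m=2$ it is not, and $T=t^3+qt^2+(1-q+q^2)t+q$.
\end{example}

\section{Semistable BPS Lie algebras}\label{sec:bps}
In this section we prove

\begin{proposition}\label{pr:bps}
For any $Q$, $Z$ and $l$ there is a set $I$, together with vectors $\be_i\in\bN^{Q_0}\cap Z^{-1}(l)$ and numbers $k_i\in\bN$ for $i\in I$, with the following properties.
\begin{enumerate}
\item Every vector occurs only finitely often among the $\be_i$, and $a_{ij}=(\be_i,\be_j)$ is an even symmetric Borcherds--Cartan matrix.
\item If the corresponding Lie algebra $\fn$ is graded by $\deg f_i=(\be_i,k_i)$, then
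$$a_Z(Q,\al)=\sum_k\dim\fn_{\al,k}\,q^k\qquad\text{for }Z(\al)\in l.$$
\end{enumerate}
\end{proposition}

For the trivial stability this is proved in \cite{DHS}. We derive the general case from the same structure theorem.

Let $\Pi_Q$ be the complex preprojective algebra of $Q$. Let $\cA$ be the category of finite-dimensional $\Pi_Q$-modules whose \emph{restriction to $Q$} is zero or semistable on the ray $l$. This condition is stronger than semistability over $\Pi_Q$. The category $\cA$ is abelian, has finite length, and is closed under extensions. Its objects of dimension vector $\al$ form the stack $\mathfrak N_\al=[\Lambda_\al/\GL_\al]$, where
$$\Lambda_\al\subset R_Z(Q,\al)\times R(Q,\al)^*$$
is the zero fibre of the moment map. The stack is connected if it is non-empty.

Let us check that $\cA$ is a 2-Calabi--Yau abelian category in the sense of \cite{DHS0,DHS}.
\begin{itemize}
\item The stack $\mathfrak N_\al$ is a global quotient and is open in the stack of all $\Pi_Q$-modules. We keep the ambient dg category used there for $\Pi_Q$, given by the derived preprojective algebra. The 2-Calabi--Yau structure, the presentations of the complexes $\mathrm{RHom}$ with their compatibilities, and the determinant line bundle are obtained by restriction. The Euler form is $(-,-)$.
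\item Let $M\in\cA$, and let $N\subset M$ be a submodule with $Z(\udim N)\in l$. Then $N$ and $M/N$ belong to $\cA$. So the map sending a short exact sequence in $\cA$ to its middle term is a base change of the corresponding map for $\Pi_Q$, and is proper.
\item The projection $\Lambda_\al\to R_Z(Q,\al)$ is affine and equivariant. Hence $\Lambda_\al$ has a good quotient $N_\al$, with an affine morphism $\rho:N_\al\to M_Z(Q,\al)$. This quasi-projective scheme is a good moduli space for $\mathfrak N_\al$.
\item The direct sum $N_\al\times N_\be\to N_{\al+\be}$ is finite. Indeed, $\Lambda_\al\times\Lambda_\be$ is the fixed locus in $\Lambda_{\al+\be}$ of a torus with centralizer $\GL_\al\times\GL_\be$. Luna's finiteness theorem \cite{Luna} applies over every affine open subset of $N_{\al+\be}$.
\end{itemize}
We can therefore use the following result, in which intersection complexes are normalized to be perverse of weight zero.

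\begin{theorem}[{\cite[Theorems 1.1, 1.2 and Corollary 1.8]{DHS}}]\label{th:dhs}
There is a Lie superalgebra $\fn=\bigoplus_\al\fn_\al$ in cohomologically graded mixed Hodge structures with the following properties.
\begin{enumerate}
\item It is the positive part of a generalized Kac--Moody superalgebra for the form $(-,-)$. Its space of generators in degree $\be$ is $H^*(N_\be,\IC)$ if $\cA$ has a simple object of dimension vector $\be$. If such a $\be$ is isotropic, the same space of generators also occurs in every degree $m\be$, $m\ge2$. There are no other generators.
\item There is an isomorphism of graded mixed Hodge structures
$$\Sym\big(\fn\otimes H^*(B\bC^*)\big)\simeq\bigoplus_\al H^{\mathrm{BM}}(\mathfrak N_\al,\bQ^{\mathrm{vir}}),$$
where $\mathrm{vir}$ denotes the Tate twist, with its shift, by half of the virtual dimension $-2\chi(\al,\al)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lm:pure}
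The Hodge structure on $H^*(N_\be,\IC)$ is pure.
\end{lemma}
\begin{proof}
We use the contraction principle. Let $p$ be an affine morphism whose source is contracted by a $\bC^*$-action onto a section $\iota$, and let $\cF$ be an equivariant complex. Then $p_*\cF\simeq\iota^*\cF$. As $p_*$ does not decrease weights and $\iota^*$ does not increase them, $p_*\cF$ is pure if $\cF$ is.

Scaling the dual arrows contracts $N_\be$ onto $M_Z(Q,\be)$, so $\rho_*\IC$ is pure. Its direct image to $M_0(Q,\be)$ is pure by properness. This direct image is equivariant for the action that scales all arrows, which contracts $M_0(Q,\be)$ to a point. A second application of the principle proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:bps}]
We count points as in \cite{Moz}. The scheme $\Lambda_\al$ is defined over $\bZ$, and its fibre over a representation $M$ of $Q$ is $\Ext^1(M,M)^*$. Therefore
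$$\sum_\al q^{\chi(\al,\al)}\frac{|\Lambda_\al(\bF_q)|}{|\GL_\al(\bF_q)|}x^\al
=\sum_{M}\frac{|\End M|}{|\Aut M|}x^{\udim M},$$
where $M$ runs over zero and the classes of semistable representations on the ray $l$. For $M=\bigoplus X^{m_X}$ we have
$$\frac{|\End M|}{|\Aut M|}=\prod_X\prod_{j=1}^{m_X}(1-q^{-je_X})^{-1}.$$
By Euler's identity and \eqref{eq:prod2}, the series equals $\Exp\big(A_l/(1-q^{-1})\big)$.

In particular $\Lambda_\al$ is polynomial-count. By Katz's theorem \cite[Appendix]{HRV}, its $E$-polynomial is its counting polynomial evaluated at $q=uv$. On the other hand, the dual of the isomorphism in Theorem \ref{th:dhs} gives
$$\sum_\al (uv)^{\chi(\al,\al)}\frac{E(\Lambda_\al)}{E(\GL_\al)}x^\al
=\Exp\bigg(\frac{\sum_\al E(\fn_\al^*)x^\al}{1-(uv)^{-1}}\bigg).$$
Hence $E(\fn_\al^*)=a_Z(Q,\al)(uv)$.

The generators of $\fn$ are pure by Lemma \ref{lm:pure}, so $\fn$ is pure and there is no cancellation in its $E$-polynomial. Thus $\fn_\al$ is concentrated in the cohomological degrees $-2k$, $k\in\bN$, and its dimension in degree $-2k$ is the coefficient of $q^k$ in $a_Z(Q,\al)$. In particular all generators are even, and $\fn\otimes\bC$ is an ordinary Lie algebra with the presentation \eqref{eq:serre}. We let $I$ index a homogeneous basis of the space of generators.
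\end{proof}

This already gives the first conjecture of \cite[\S7]{MR}.

\begin{corollary}\label{cr:kac}
For any $Q$, $Z$ and $\al$ we have $a_Z(Q,\al)\in\bN[q]$.
\end{corollary}

\section{Configurations on an elliptic curve}\label{sec:conf}
In this section and the next, $\fn$ is associated with an arbitrary even symmetric Borcherds--Cartan matrix. Fix a non-zero $d\in\bN^I$. Only the support of $d$ will matter, so we assume that it is all of $I$.

Choose a set $P$ of $n=|d|$ elements and a colouring $\ka:P\to I$ with $d_i$ elements of colour $i$. For $a,b\in P$ and $S\subset P$ put
$$w_{ab}=-(\ka(a),\ka(b)),\qquad
c(S)=\sum_{\{a,b\}\subset S}w_{ab}=c\Big(\sum_{a\in S}\ka(a)\Big),$$
where the first sum is over two-element subsets. We call $S$ \emph{good} if $c(S)>0$. A good subset has at least two elements.

\subsection{The Fulton--MacPherson space}
Let $E$ be a complex elliptic curve, and let $\pi:X\to E^P$ be the Fulton--MacPherson compactification of the space of configurations of distinct points of $E$ labelled by $P$. We recall its properties from \cite{FM}.

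The variety $X$ is smooth and projective, and permutations of $P$ and translations of $E$ act on it. Its boundary has simple normal crossings, with one component $D_S$ for every $S\subset P$ with $|S|\ge2$. The scheme-theoretic preimage of the diagonal on which the points of $S$ coincide is $\sum_{S'\supset S}D_{S'}$. Hence, if $\Delta_{ab}$ denotes the divisor $x_a=x_b$, then
\begin{equation}\label{eq:L}
\pi^*L=\sum_Sc(S)D_S,\qquad\text{where }L=\sum_{\{a,b\}\subset P}w_{ab}\Delta_{ab}.
\end{equation}

The intersection $D_\cT=\bigcap_{S\in\cT}D_S$ is non-empty if and only if the family $\cT$ is \emph{nested}, that is, any two members are disjoint or comparable. A nested family is the same as a forest of rooted trees with set of leaves $P$. Its maximal members, together with the remaining singletons, form a partition $b(\cT)$ of $P$, whose parts we call \emph{blocks}. The stratum $D_\cT$ maps onto the diagonal $E^{b(\cT)}$. It is birational over $E^{b(\cT)}$ to the product of $E^{b(\cT)}$ with a projective space.

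We will study the reduced divisor
$$D=\sum_{S\text{ good}}D_S .$$

\subsection{Complexes of trees}
For a nested family $\cT$, let $\det\cT$ be the top exterior power of $\bC^\cT$, placed in degree $|\cT|$. For $S\subset P$ with $|S|\ge2$ put $\cK(S)=\bigoplus\det\cT$, the sum being over the nested families of good subsets of $S$ that contain $S$. The differential is the sum of all ways to add a good subset. Thus $\cK(S)=0$ unless $S$ is good. For a singleton we put $\cK(S)=\bC$ in degree $0$.

Let $\Lie(S)$ be the multilinear part of the free Lie algebra on $S$. Let $\fl(S)$ be its quotient by the span of all Lie monomials that contain a bracket whose set of letters is not good.

\begin{lemma}\label{lm:trees}
The cohomology of $\cK(S)$ is concentrated in degree $|S|-1$, where it is $\fl(S)\otimes\det\bC^S$.
\end{lemma}
\begin{proof}
We may assume that $S=P$ and that $P$ is good. Let $F$ be a fibre of $D_P\to E$. It has dimension $n-2$. Let $D'$ be the sum of the divisors $D_{S}|_F$ over the good proper subsets $S$ of $P$. Resolve $\cO_F(-D')$ by the structure sheaves of $F$ and of the strata of $D'$. These varieties are smooth, projective and rational, so
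$$H^{p+1}(\cK(P))\simeq H^p(F,\cO(-D')).$$

The morphism $\pi$ factors through the blow-up of the small diagonal, and the exceptional divisor pulls back to $D_P$. So $H=-D_P|_F$ is the pull-back of the hyperplane class under a birational morphism $F\to\bP^{n-2}$. In particular it is nef and big. Since $\pi$ contracts $F$, equation \eqref{eq:L} gives
$$\sum_{S\ne P}c(S)D_S|_F\equiv c(P)H,\qquad c(P)>0.$$
For small rational $\eps>0$, the divisor $D'$ is the round-up of $\eps$ times the left hand side. By the Kawamata--Viehweg theorem $\omega_F(D')$ has no higher cohomology. Serre duality proves the first claim.

The families of size $n-1$ are the binary trees, and the families of size $n-2$ are the trees with a single ternary vertex. Suppose first that we allow all subsets. Then the cokernel of the last differential is the usual presentation of $\Lie(P)\otimes\det\bC^P$ by antisymmetric monomials and Jacobi identities \cite{GK}. The complex $\cK(P)$ is the quotient of this larger complex by the span of the families with a member that is not good. This gives the second claim.
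\end{proof}

\subsection{Lie algebra homology}
We allow some of the points to be fixed. Let $J\subset I$, and put
$$P_J=\ka^{-1}(J),\qquad P_0=P\setminus P_J,\qquad m=|P_J|,\qquad V=\bigotimes_{b\in P_0}V_J(\ka(b)).$$
Let $\Sigma_J$ be the group of colour-preserving permutations of $P_J$. For $y\in E^{P_0}$, let $X_y$ be the fibre over $y$ of $X\to E^{P_0}$. If $J=I$, then $X_y=X$ and $V=\bC$.

\begin{proposition}\label{pr:lie}
For general $y$ we have
$$H^{m-k}\big(X_y,\cO(-D)\big)^{\sgn}\simeq H_k(\fn_J,S\fn_J\otimes V)_d,$$
where the superscript denotes the sign-isotypic part for $\Sigma_J$.
\end{proposition}
\begin{proof}
For general $y$ the fibre $X_y$ is smooth, and $D$ restricts to a divisor with simple normal crossings. The strata $D_{\cT,y}=D_\cT\cap X_y$ correspond to the nested families $\cT$ of good subsets in which every block contains at most one element of $P_0$. Call a block \emph{free} if it does not meet $P_0$, and let $b'(\cT)$ be the set of free blocks.

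The stratum $D_{\cT,y}$ is birational over $E^{b'(\cT)}$ to the product of $E^{b'(\cT)}$ with a projective space. Hence the pull-back of translation-invariant $(0,*)$-forms is a quasi-isomorphism from $\bigwedge^*\bC^{b'(\cT)}$ to the Dolbeault complex of $D_{\cT,y}$. These maps commute with restriction to smaller strata and with $\Sigma_J$. Resolving $\cO(-D)$ by the structure sheaves of the strata, we find that $H^*(X_y,\cO(-D))$ is the cohomology of the complex
$$C=\bigoplus_\cT\det\cT\otimes{\textstyle\bigwedge^*}\bC^{b'(\cT)} .$$
The differential adds a member to $\cT$ and restricts the forms. It preserves the exterior degree, which we denote by $j$.

Filter $C$ by the number of blocks. The associated graded complex is a sum over partitions of $P$. Each summand is the tensor product of an exterior algebra with the complexes $\cK(S)$ of all blocks $S$. By Lemma \ref{lm:trees}, the first page of the spectral sequence is
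\begin{equation}\label{eq:page}
\bigoplus_{\text{partitions}}\
\bigotimes_{S\text{ free}}\big(\fl(S)\otimes\det\bC^S\otimes\bC[\eta]\big)\otimes
\bigotimes_{S\text{ not free}}\big(\fl(S)\otimes\det\bC^S\big).
\end{equation}
Here $\bC[\eta]=H^*(E,\cO)$, with $\eta$ of degree $1$, and $\fl(S)\otimes\det\bC^S$ has degree $|S|-1$. A term with $r$ free blocks and exterior degree $j$ has degree $m-r+j$. As $j$ is preserved, only the first differential can be non-zero.

The first differential joins two trees under a new root. On the spaces $\fl(S)$ it is therefore the bracket. If both blocks are free, it multiplies their copies of $\bC[\eta]$. If only one is free, it sets the variable $\eta$ of that block to zero. So, up to the twist by $\det\bC^P$, the complex \eqref{eq:page} is the multilinear part of a Chevalley--Eilenberg complex. The Lie superalgebra is $\bigoplus_{S\subset P_J}\fl(S)\otimes\bC[\eta]$, and the module is the tensor product over $b\in P_0$ of the spaces $\bigoplus_{S\subset P_J}\fl(S\cup\{b\})$.

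Because of the twist, passing to the sign-isotypic part amounts to taking the coinvariants of this multilinear part under $\Sigma_J$. This replaces each letter $a\in P_J$ by $f_{\ka(a)}$. By Lemma \ref{lm:casimir}, the result is the component of degree $d$ of the Chevalley--Eilenberg complex of $\fn_J\otimes\bC[\eta]$ with coefficients in $V$, namely
$$\bigoplus_{k,j}\Big({\textstyle\bigwedge^k}\fn_J\otimes S^j\fn_J\otimes V\Big)_d .$$
This complex computes $H_*(\fn_J,S\fn_J\otimes V)_d$. The summand indexed by $(k,j)$ has $r=k+j$ free blocks, so it lies in degree $m-k$.
\end{proof}

\section{Vanishing of higher homology}\label{sec:van}
We keep the notation of the previous section. Assume now that $d$ is numerically connected and that $(d,i)\le0$ whenever $d_i\ge2$. Put
$$J=\{i\in I\mid d_i\ge2,\ (d,i)=0\}.$$
These colours account for the directions in which $L$ fails to be positive, apart from translations.

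\begin{lemma}\label{lm:finite}
We have $J\ne I$, and $(a_{ij})_{i,j\in J}$ is the Cartan matrix of a semisimple Lie algebra. Moreover, $H_k(\fn_J,S\fn_J\otimes V)_d=0$ for $k>0$.
\end{lemma}
\begin{proof}
If $i\in J$ were imaginary, then $(d,i)=0$ would force $a_{ij}=0$ for all $j$. Then $(i,d-i)=0$ with $d-i\ne0$, which is impossible. So all indices in $J$ are real.

Suppose that $J=I$. By \cite[Theorem 4.3]{Kac} the matrix is of affine type and $d=r\delta$. The minimal imaginary root $\delta$ has a coordinate equal to $1$, so $r\ge2$. Then $(\delta,d-\delta)=0$ gives a contradiction.

Let $d'$ be the restriction of $d$ to a connected component of $J$. For $i$ in this component we have $(d',i)\ge(d,i)=0$. At least one of these inequalities is strict, as $I$ is connected. By the same theorem the component is of finite type.

By \eqref{eq:module}, $V$ is a finite-dimensional $\fg_J$-module. The coroot $h_i$, $i\in J$, acts on vectors of degree $d$ by $-(d,i)=0$. So the last claim is Theorem \ref{th:hess}.
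\end{proof}

Choose $b_0\in P_0$. Let $U\subset E^P$ be the abelian subvariety $x_{b_0}=0$, and let $Y=\pi^{-1}(U)$. Translations give a $\Sigma_J$-equivariant isomorphism
\begin{equation}\label{eq:split}
X\simeq E\times Y,
\end{equation}
under which the boundary divisors are pulled back from $Y$. We use the same letters for divisors and their restrictions. Consider the homomorphism
$$g:U\to W=E^{P_0\setminus\{b_0\}}\times E^J$$
that records the points $x_b$ for $b\in P_0\setminus\{b_0\}$ and the sums $\sum_{\ka(a)=i}x_a$ for $i\in J$. It is surjective and $\Sigma_J$-invariant, and its kernel is connected.

\begin{lemma}\label{lm:nef}
On $U$ we have $L\equiv g^*M$ for an ample $\bQ$-divisor $M$ on $W$.
\end{lemma}
\begin{proof}
Up to a positive factor, the Hermitian form of $L$ on $\bC^P$ is
$$h(z)=\sum_{\{a,b\}\subset P}w_{ab}|z_a-z_b|^2 .$$
Let $\zeta_i$ be the mean of the coordinates of colour $i$, and write $z_a=\zeta_{\ka(a)}+u_a$. Then
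$$h(z)=-\sum_{i<j}a_{ij}d_id_j|\zeta_i-\zeta_j|^2-\sum_i(d,i)\sum_{\ka(a)=i}|u_a|^2 .$$
All terms are non-negative, since $u_a=0$ if $d_{\ka(a)}=1$. As $I$ is connected, $h(z)=0$ if and only if all $\zeta_i$ are equal and $u_a=0$ for $a\in P_0$. On the hyperplane $z_{b_0}=0$ these conditions define the tangent space of $\ker g$. So $h$ descends to a positive definite form on the tangent space of $W$, whose imaginary part is rational on the lattice.
\end{proof}

\begin{proposition}\label{pr:van}
We have $H^k(Y,\omega_Y(D))^{\sgn}=0$ for $k>0$, where the sign-isotypic part is taken for $\Sigma_J$.
\end{proposition}
\begin{proof}
Let $f=g\pi:Y\to W$. By \eqref{eq:L}, the divisor $D$ is the round-up of $\eps\pi^*L$ for small rational $\eps>0$. By Lemma \ref{lm:nef}, Theorem \ref{th:kollar} applies to $f$ and $D$. The group $\Sigma_J$ acts trivially on $W$, so
$$\cF^k=\big(R^kf_*\omega_Y(D)\big)^{\sgn}$$
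is a direct summand of $R^kf_*\omega_Y(D)$. Thus $\cF^k$ is torsion-free, and the Leray spectral sequence gives $H^k(Y,\omega_Y(D))^{\sgn}=H^0(W,\cF^k)$. It suffices to show that $\cF^k$ vanishes generically for $k>0$.

Let $y\in E^{P_0}$ be general subject to $y_{b_0}=0$. By translation invariance, Proposition \ref{pr:lie} holds for $y$. Let $W_y\simeq E^J$ be the corresponding fibre of $W\to E^{P_0\setminus\{b_0\}}$, and let $f_y:X_y\to W_y$ be the restriction of $f$. Generic base change gives
$$\cF^k|_{W_y}\simeq\big(R^kf_{y*}\omega_{X_y}(D)\big)^{\sgn}.$$
Theorem \ref{th:kollar} also applies to $f_y$, and its hypothesis is numerical. So $\cF^k|_{W_y}\otimes N$ has no higher cohomology for any $N\in\operatorname{Pic}^0(W_y)$. In particular,
$$H^0(W_y,\cF^k|_{W_y})=H^k\big(X_y,\omega_{X_y}(D)\big)^{\sgn}.$$
By Serre duality and Proposition \ref{pr:lie}, this space is dual to $H_k(\fn_J,S\fn_J\otimes V)_d$. For $k>0$ it vanishes by Lemma \ref{lm:finite}.

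Consequently all sheaves $\cF^k|_{W_y}\otimes N$ have Euler characteristic zero, and hence have no cohomology at all. The Fourier--Mukai transform of $\cF^k|_{W_y}$ is therefore zero. As this transform is an equivalence \cite{Muk}, we obtain $\cF^k|_{W_y}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:van}]
By Proposition \ref{pr:van} and Serre duality, the sign-isotypic part of $H^*(Y,\cO(-D))$ for $\Sigma_J$ is concentrated in degree $n-1$. By \eqref{eq:split} and the K\"unneth formula, that of $H^*(X,\cO(-D))$ is concentrated in degrees $n-1$ and $n$. It contains the sign-isotypic part for the larger group $\Sigma_I$. Proposition \ref{pr:lie}, applied with $I$ in place of $J$, shows that $H_k(\fn,S\fn)_d=0$ for $k\ge2$.

For the second claim we use the standard homotopy for the Connes differential. Let $\deg$ be the derivation of $\fn$ that acts on $\fn_\ga$ by $|\ga|$. The Lie superalgebra $\fn\otimes\bC[\eta]$ has the odd derivations $\deg\otimes\eta$ and $1\otimes\partial_\eta$. Both have square zero, and their anticommutator is $\deg$. They act on the homology, and $\deg$ is invertible in degree $d$. So the first of them induces an exact sequence
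$$0\to H_0(\fn,S^{j+1}\fn)_d^*\to H_1(\fn,S^j\fn)_d^*\to H_2(\fn,S^{j-1}\fn)_d^*$$
of dual spaces. The last term is zero.
\end{proof}

\section{Positivity}\label{sec:pos}
For a Lie algebra $\fn$ as above, define polynomials $\tau_d(t)$ by
\begin{equation}\label{eq:tau}
\prod_{\ga}\bigg(\frac{1-z^\ga}{1-tz^\ga}\bigg)^{\dim\fn_\ga}=1+(t-1)\sum_{d\ne0}\tau_d(t)z^d .
\end{equation}
The coefficient of $t^jz^d$ on the left is the Euler characteristic of $H_*(\fn,S^j\fn)_d$. So, under the assumptions of Theorem \ref{th:van},
\begin{equation}\label{eq:coinv}
\tau_d(t)=\sum_{j\ge0}t^j\dim H_0(\fn,S^{j+1}\fn)_d .
\end{equation}
The remaining numerically connected vectors are treated by the analogue of the rule that a bridge multiplies the Tutte polynomial by $t$. In finite type this reduction is used in \cite{Bro}.

\begin{lemma}\label{lm:bridge}
Let $d$ be numerically connected, and let $i\in I$ satisfy $d_i\ge2$ and $(d,i)>0$. Then $d-i$ is numerically connected and $\tau_d=t\,\tau_{d-i}$.
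\end{lemma}
\begin{proof}
The index $i$ is real, and $(i,d-i)<0$ gives $(d,i)=1$. Let $d-i=\be+\ga$ with non-zero $\be,\ga\in\bN^I$. Adding the inequalities $(\be+i,\ga)\le-1$ and $(\be,\ga+i)\le-1$, we get $2(\be,\ga)-1\le-2$. Hence $(\be,\ga)<0$.

Let $\Theta$ be the series \eqref{eq:tau}, and let $\Theta'$ be the same product without the factor $\ga=i$. Then $(1-tz_i)\Theta=(1-z_i)\Theta'$. The series $\Theta'$ is invariant under $s_i$, and $s_id=d-i$. So the coefficient of $z^d$ on the right vanishes. On the left it equals $(t-1)(\tau_d-t\,\tau_{d-i})$.
\end{proof}

By \eqref{eq:coinv}, Lemma \ref{lm:bridge} and induction on $|d|$, we obtain

\begin{theorem}\label{th:tau}
If $d$ is numerically connected, then $\tau_d\in\bN[t]$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:cat}]
Let $l$ be the ray through $Z(\al)$, and take $I$, $\be_i$, $k_i$ and $\fn$ from Proposition \ref{pr:bps}. For $d\in\bN^I$ put $\be(d)=\sum d_i\be_i$ and $k(d)=\sum d_ik_i$. The substitution $z_i=q^{k_i}x^{\be_i}$ turns the left hand side of \eqref{eq:tau} into $\Exp((t-1)A_l)$. Therefore
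\begin{equation}\label{eq:sum}
T_Z(Q,\al;t,q)=\sum_{\be(d)=\al}q^{k(d)}\tau_d(t),
\end{equation}
and the sum is finite. The map $d\mapsto\be(d)$ preserves the bilinear forms and sends non-zero elements of $\bN^I$ to non-zero dimension vectors. If $\al$ is numerically connected, then so is every $d$ in \eqref{eq:sum}. Theorem \ref{th:main} now follows from Theorem \ref{th:tau}.

Assume moreover that $(\al,v)\le0$ whenever $\al_v\ge2$. If $\be(d)=\al$ and $d_i\ge2$, then $2\be_i\le\al$. So $\be_i$ is supported on vertices with $\al_v\ge2$, and $(d,i)=(\al,\be_i)\le0$. Hence \eqref{eq:coinv} applies to every term of \eqref{eq:sum}, which proves Theorem \ref{th:cat}.
\end{proof}

The second conjecture of \cite[\S7]{MR} is the case $\al=\one$.

\begin{corollary}\label{cr:tutte}
For any $Q$ and $Z$ we have $T_Z(Q;t,q)\in\bN[t,q]$.
\end{corollary}
\begin{proof}
If $Q$ is connected, then $\one$ is numerically connected, and we apply Proposition \ref{pr:special}. In general $T_Z(Q;t,q)$ is the product of the polynomials of the components if these all lie on the same ray, and it is zero otherwise.
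\end{proof}

\begin{corollary}\label{cr:cusp}
Let $\al$ be numerically connected and $p=1-\chi(\al,\al)$. If the category $\cA$ of Section \ref{sec:bps} has a simple object of dimension vector $\al$, then
$$T_Z(Q,\al;0,q)=\sum_kq^k\dim\IH^{2p-2k}(N_\al).$$
Otherwise $T_Z(Q,\al;0,q)=0$.
\end{corollary}
\begin{proof}
The space $H_0(\fn,\fn)$ has the basis $f_i$, $i\in I$. By \eqref{eq:coinv} and Lemma \ref{lm:bridge}, a numerically connected $d$ has $\tau_d(0)=1$ if $d\in I$, and $\tau_d(0)=0$ otherwise. So at $t=0$ the sum \eqref{eq:sum} counts the generators of degree $\al$. These are described in Theorem \ref{th:dhs}. Proper multiples of isotropic vectors are not numerically connected, and $\dim N_\al=2p$ if a simple object exists \cite{DHS}.
\end{proof}

Finally, let $\fg$ be a Kac--Moody algebra with a symmetric Cartan matrix and simple roots $\al_i$. Its Kostka--Foulkes polynomial $K_{\la\mu}(t)$ is the coefficient of $e^\mu$ in
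$$\operatorname{ch}L(\la)\prod_{\ga>0}\bigg(\frac{1-e^{-\ga}}{1-te^{-\ga}}\bigg)^{\dim\fg_\ga}.$$

\begin{corollary}\label{cr:kostka}
Let $\la$ and $\mu=\la-\sum v_i\al_i$, with $v_i\in\bN$, be dominant integral weights. Assume that every connected component of the support of $v$ contains an index $i$ with $\la(h_i)>0$. Then $K_{\la\mu}\in\bN[t]$.
\end{corollary}
\begin{proof}
Add a real index $\infty$ with $a_{i\infty}=-\la(h_i)$, and put $d=v+\infty$. Taking the part of \eqref{eq:tau} that is linear in $z_\infty$ and using \eqref{eq:module}, we get $\tau_d=K_{\la\mu}$. The vector $d$ is indivisible and has connected support, and $(d,i)=-\mu(h_i)\le0$ for $i\ne\infty$. By Lemma \ref{lm:fund} it is numerically connected.
\end{proof}

\begin{remark}
For $\al=\one$ and the trivial stability, the coefficients of the Tutte polynomial count spanning trees with given internal and external activity. By Theorem \ref{th:cat} there is then a homogeneous basis of the coinvariants of $S\fn$ in degree $\one$ indexed by the spanning trees. We do not know a combinatorial model for such a basis for general $\al$.
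\end{remark}

\end{document}
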